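\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\vspan}{\operatorname{span}}
\newcommand{\II}{\operatorname{II}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Critical points of affine quermassintegrals]{An Alexandrov theorem\\for affine quermassintegrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^n$ be a convex body, and $\Phi_k$, $1\leq k\leq n-1$, be one of Lutwak's affine quermassintegrals. We prove that $K$ is a critical point of $\Phi_k$ under volume-preserving deformations only if it is an ellipsoid. No regularity is assumed. This strengthens the theorem of Milman--Yehudayoff on local minimizers. For $\C^2$ bodies it characterizes ellipsoids by the constancy of a nonlocal affine analogue of the $(n-k)$th mean curvature. We also show that an ordering of this curvature in one direction forces an affine reflection symmetry. The proof rests on the convexity of certain rearrangements of the projection function along continuous Steiner symmetrization.
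\end{abstract}


\subjclass[2020]{Primary 52A20, 52A40; Secondary 53A15, 53C24.}

\keywords{Affine quermassintegral, Critical point, Characterization of ellipsoids, Continuous Steiner symmetrization, Shadow system, Ordered curvature.}

\maketitle

\section{Introduction}
Lutwak \cite{lutwak1984} defined the \emph{affine quermassintegrals} of a convex body $K\subset\R^n$ by
$$
\Phi_k(K):=\frac{|B^n|}{|B^k|}\left(\int_{\Gr(n,k)}|P_FK|^{-n}\,dF\right)^{-1/n},\qquad 1\leq k\leq n-1,
$$
where $P_F$ is the orthogonal projection onto the $k$-dimensional subspace $F$. Grinberg \cite{grinberg1991} showed that they are invariant under volume-preserving affine maps. Milman--Yehudayoff \cite{milman-yehudayoff2023} proved Lutwak's conjecture \cite{lutwak1988} that ellipsoids minimize $\Phi_k$ among convex bodies of a given volume, and showed that there are no other local minimizers. This leaves the question which Alexandrov \cite{alexandrov1962} answered for surface area: are there any other critical points?

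The formula for $\Phi_k$ makes sense for any compact set with interior points. We say that $K$ is a \emph{critical point} of $\Phi_k$ if $\frac{d}{d\tau}\big|_{\tau=0}\Phi_k(\Psi_\tau K)=0$ whenever $\Psi_\tau$ is the flow of a smooth compactly supported vector field which is divergence free near $K$. When $M:=\partial K$ is $\C^2$, with second fundamental form $\II\geq0$, the curvature attached to this problem is
\begin{equation}\label{eq:H}
H_k(q):=\int_{\Gr(T_qM,\,n-k)}|P_{L^\perp}K|^{-n-1}\det\big(\II_q|_L\big)\,dL,\qquad q\in M.
\end{equation}
Without the factor $|P_{L^\perp}K|^{-n-1}$, this would be the normalized $(n-k)$th mean curvature of $M$. We answer the above question for all $k$ and all convex bodies:

\begin{theorem}\label{thm:main}
Let $K\subset\R^n$ be a convex body, and $1\leq k\leq n-1$. Then $K$ is a critical point of $\Phi_k$ if and only if it is an ellipsoid. When $\partial K$ is $\C^2$, this happens if and only if $H_k$ is constant.
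\end{theorem}

For $k=1$, constancy of $H_k$ forces $K$ to be centrally symmetric. The statement then reduces to the classical fact that closed convex affine spheres are ellipsoids, see \cite[Sec.~10.5]{schneider2014}. For $k=n-1$, the curvature \eqref{eq:H} is an anisotropic mean curvature whose anisotropy depends on $K$. An Alexandrov theorem for this nonlocal affine mean curvature was recently obtained by Dai--Wang \cite{dai-wang2026b}, through its anisotropic counterpart. For $2\leq k\leq n-2$, the equation $H_k=\text{const}$ is fully nonlinear as well as nonlocal and anisotropic. As far as we know, these cases were open even for smooth bodies of positive curvature. We do not treat nonconvex sets here.

Theorem \ref{thm:main} follows from a statement about a single direction, which holds also for the \emph{$L^p$-moment quermassintegrals} $Q_{k,p}$ of \cite{milman-yehudayoff2023}. These are obtained from $\Phi_k=Q_{k,-n}$ by using the $L^p$-mean of $|P_FK|$, or its geometric mean if $p=0$. Let $H_{k,p}$ be given by \eqref{eq:H} with $p-1$ in place of the exponent $-n-1$. Fix $e\in\Sph^{n-1}$, and put $\pi:=P_{e^\perp}$. A \emph{shear} parallel to $e$ is a flow of the form $q\mapsto q+\tau\chi(\pi q)e$, where $\chi$ is a smooth function on $e^\perp$. An \emph{affine reflection} in the direction $e$ is an affine map which fixes a hyperplane pointwise, and whose linear part sends $e$ to $-e$.

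\begin{theorem}\label{thm:direction}
Let $K\subset\R^n$ be a convex body, $1\leq k\leq n-1$, $p\geq-n$, and $e\in\Sph^{n-1}$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] the first variation of $Q_{k,p}$ at $K$ vanishes under all shears parallel to $e$;
\item[(b)] $\partial K$ is $\C^2$, and $H_{k,p}(q^+)\leq H_{k,p}(q^-)$ for the upper and lower endpoints $q^\pm$ of each chord parallel to $e$ which meets $\inte K$.
\end{enumerate}
Then $K$ is invariant under an affine reflection in the direction $e$. If $p>-n$, then this reflection is orthogonal.
\end{theorem}

In particular, every convex critical point of $Q_{k,p}$ with $p>-n$ is a ball. Conditions of type (b) were introduced by Li--Nirenberg \cite{li-nirenberg2006}. For $p=1$, case (b) is a theorem of Ghomi \cite{ghomi2026}, obtained earlier for $k=n-1$ by Li--Yan--Yao \cite{li-yan-yao2021}. As in those works, we use translation invariance to turn the ordering into an equality. As in \cite{ghomi2026}, we then test that equality against the continuous Steiner symmetrization $K_t$, which joins $K_1=K$ to its Steiner symmetral $K_0$ with respect to $e^\perp$. Milman--Shabelman--Yehudayoff \cite{msy2025} used the first variation along such a path to classify the fixed points of the intersection body operator; see also \cite{dai-wang2026a,lin-xing2026,zhang-qiu2026}. To conclude, one has to know that symmetrization lowers $Q_{k,p}$ to first order:

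\begin{theorem}\label{thm:rigidity}
Let $K$, $k$, $p$, and $e$ be as in the first sentence of Theorem \ref{thm:direction}. Then $Q_{k,p}(K_t)$ is nondecreasing on $[0,1]$. If
\begin{equation}\label{eq:flat}
\liminf_{t\to1^-}\frac{Q_{k,p}(K)-Q_{k,p}(K_t)}{1-t}=0,
\end{equation}
then $K$ is invariant under an affine reflection in the direction $e$, which is orthogonal if $p>-n$.
\end{theorem}

For $p=1$, this follows from Hadwiger's equality condition \cite[p.~261]{hadwiger1957} and Shephard's convexity theorem \cite{shephard1964}. For $p=-n$, the monotonicity is due to Milman--Yehudayoff, who also proved that $\Phi_k(K_0)=\Phi_k(K)$ for \emph{every} $e$ only if $K$ is an ellipsoid \cite[Thm.~1.4]{milman-yehudayoff2023}. We use their splitting of the Grassmannian and the joint convexity which underlies their Projection Rolodex, written in an affine chart. The analysis of \eqref{eq:flat} is self-contained, involves only one direction, and is the same for all $k$.

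Sections \ref{sec:prelim} and \ref{sec:shear} set up the coordinates and the first variation. Theorem \ref{thm:rigidity} is proved in Section \ref{sec:rigidity}, and the other two theorems in Section \ref{sec:proofs}. Appendix \ref{app:curvature} identifies $H_{k,p}$ as the density of the first variation, and Appendix \ref{app:minkowski} treats variations by Minkowski addition.

\section{Preliminaries: Grassmannians and Convexity}\label{sec:prelim}
By a \emph{convex body} we mean a compact convex set with interior points, and $|\cdot|$ denotes volume in the appropriate dimension, or the norm of a vector. The Grassmannian $\Gr(V,j)$ of $j$-dimensional subspaces of a Euclidean space $V$ carries its invariant probability measure, and $\Gr(n,j):=\Gr(\R^n,j)$. Throughout we fix $1\leq k\leq n-1$, $p\geq-n$, $e\in\Sph^{n-1}$, and set $m:=n-k\geq1$.

Let $f(s):=s^p/p$ if $p\neq0$, and $f(s):=\log s$ if $p=0$. So $f'(s)=s^{p-1}>0$. Put
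$$
I(A):=\int_{\Gr(n,k)}f\big(|P_FA|\big)\,dF.
$$
Then $Q_{k,p}$ is a smooth function of $I$ with positive derivative. Hence we may work with $I$ in all three theorems.

For $Y\in\Gr(e^\perp,m)$ and $y\in Y$, set
$$
E:=Y^\perp\cap e^\perp,\qquad F(Y,y):=E\oplus\vspan\{e+y\},\qquad \omega(y):=\sqrt{1+|y|^2}.
$$
The sum is orthogonal, and $\dim E=k-1$. When $k=1$, an integral over $E=\{0\}$ means evaluation at $0$. Each $F\in\Gr(n,k)$ with $P_Fe\neq0$ equals $F(Y,y)$ for exactly one pair $(Y,y)$, which is determined by $E=F\cap e^\perp$ and $P_Fe=(e+y)/\omega^2$. The next formula is a version of the one used in \cite{milman-yehudayoff2023}.

\begin{lemma}\label{lem:chart}
There is a constant $C_0=C_0(n,k)>0$ such that, for all bounded measurable functions $g$,
$$
\int_{\Gr(n,k)}g(F)\,dF=C_0\int_{\Gr(e^\perp,m)}\int_Y g\big(F(Y,y)\big)\,\omega(y)^{-n}\,dy\,dY.
$$
\end{lemma}

\begin{proof}
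Both sides define measures which are invariant under the orthogonal group of $e^\perp$. This group acts transitively on the pairs $(Y,y)$ with a given $|y|$. So it is enough to compare the distributions of $|y|$. On the left, $|y|^2=|P_{F^\perp}e|^2/|P_Fe|^2$ is distributed as the quotient of independent chi-square variables with $m$ and $k$ degrees of freedom. Hence $|y|$ has density proportional to $s^{m-1}(1+s^2)^{-n/2}$, as it does on the right.
\end{proof}

We use the Brunn--Minkowski inequality \cite[Thm.~7.1.1]{schneider2014} in the following form. For convex bodies $A_0,A_1\subset Y$ and $0<\theta<1$,
\begin{equation}\label{eq:BM}
\big|(1-\theta)A_0+\theta A_1\big|\geq\min\big\{|A_0|,|A_1|\big\},
\end{equation}
with equality only if $A_1$ is a translate of $A_0$. The following observation will be applied twice in Section \ref{sec:rigidity}.

\begin{lemma}\label{lem:slope}
Let $U$ be an open convex subset of a Euclidean space, and $g,\sigma\colon U\to\R$. If $g(u)+t\sigma(u)$ is a convex function of $(u,t)\in U\times[-1,1]$, then $\sigma$ is constant.
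\end{lemma}

\begin{proof}
For each $u\in U$ choose a subgradient of the given function at the interior point $(u,0)$. It has the form $(\zeta(u),\sigma(u))$. The subgradient inequality at $(u,0)$, evaluated at $(u',\pm1)$, gives the first of the bounds
$$
|\sigma(u')-\sigma(u)|\leq g(u')-g(u)-\langle\zeta(u),u'-u\rangle\leq\langle\zeta(u')-\zeta(u),u'-u\rangle.
$$
The second one is the subgradient inequality at $(u',0)$, evaluated at $(u,0)$. Now cut a segment $[u_0,u_1]\subset U$ into $N$ equal pieces, and add these bounds. The sum telescopes to
$$
|\sigma(u_1)-\sigma(u_0)|\leq\frac1N\langle\zeta(u_1)-\zeta(u_0),u_1-u_0\rangle.
$$
Letting $N\to\infty$ finishes the proof.
\end{proof}

\section{The Shear Variation}\label{sec:shear}
Let $D:=\pi K$, and $\Omega$ be the interior of $D$ in $e^\perp$. Then
$$
K=\{x+ze\mid x\in D,\ u^-(x)\leq z\leq u^+(x)\},
$$
where $u^+$ and $-u^-$ are bounded, concave, and upper semicontinuous on $D$, and are continuous on $\Omega$. Write $u^\pm=c\pm r$, so that $c$ is the height of the midpoints of the chords parallel to $e$. For a bounded function $\chi$ on $D$, set
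$$
K^\chi:=\{q+\chi(\pi q)e\mid q\in K\}.
$$
The \emph{continuous Steiner symmetrization} of $K$ is the family
$$
K_t:=K^{(t-1)c},\qquad -1\leq t\leq1.
$$
The set $K_t$ lies between the graphs of $-(r-tc)$ and $r+tc$. Both functions $r\pm tc$ are convex combinations of $u^+$ and $-u^-$, so $K_t$ is a convex body. These bodies have the same volume and lie in a fixed ball. Hence there are constants $\alpha,\beta>0$ with
\begin{equation}\label{eq:bounds}
\alpha\leq|P_FK_t|\leq\beta\qquad\text{for all $F$ and $t$.}
\end{equation}

Call $\chi$ \emph{admissible} if it is continuous on $D$, or equals $(t-1)c$ for some $t\in[-1,1]$. In either case the slices $K^\chi\cap P_E^{-1}(\xi)$, for $\xi\in P_ED$, are compact and connected. So $P_{F(Y,y)}$ maps each of them onto a segment parallel to $e+y$. The coordinate of $x+ze$ along that segment is $(\langle x,y\rangle+z)/\omega(y)$. Thus, with $D_\xi:=D\cap(\xi+Y)$, Fubini's theorem gives
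\begin{equation}\label{eq:projection}
\begin{split}
\omega(y)\,\big|P_{F(Y,y)}K^\chi\big|=\int_{P_ED}\Big(&\max_{D_\xi}\big(\langle\cdot,y\rangle+u^++\chi\big)\\
&-\min_{D_\xi}\big(\langle\cdot,y\rangle+u^-+\chi\big)\Big)\,d\xi.
\end{split}
\end{equation}

Take $\chi=0$, and fix $Y$ and $\xi$. The maximum in \eqref{eq:projection} is a convex function of $y$, and $x-\xi$ is a subgradient of it for every maximizing point $x$. So the maximizing point is unique for almost every $y$, and likewise for the minimum. By Fubini's theorem and Lemma \ref{lem:chart}, for almost every $F=F(Y,y)$ the maximizing point $x^+(\xi,y)$ and the minimizing point $x^-(\xi,y)$ are unique for almost every $\xi$. For continuous $\chi$ we define
\begin{equation}\label{eq:deltaI}
\begin{split}
b_F(\chi)&:=\frac1{\omega(y)}\int_{P_ED}\big(\chi(x^+)-\chi(x^-)\big)\,d\xi,\\
\delta I(\chi)&:=\int_{\Gr(n,k)}|P_FK|^{p-1}\,b_F(\chi)\,dF.
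\end{split}
\end{equation}
Note that $|b_F(\chi)|\leq C\sup|\chi|$, where $C$ depends only on $K$. By dominated convergence, these definitions extend continuously to bounded pointwise limits of continuous functions. The function $c$, which may be discontinuous on $\partial\Omega$, is such a limit because $u^\pm$ are bounded and semicontinuous. The approximating functions may be taken to be smooth.

\begin{lemma}\label{lem:variation}
For every admissible $\chi$, and almost every $F$,
\begin{equation}\label{eq:subgradient}
|P_FK^\chi|\geq|P_FK|+b_F(\chi).
\end{equation}
If $\chi$ is continuous, then $\frac{d}{d\tau}\big|_{\tau=0}I(K^{\tau\chi})=\delta I(\chi)$.
\end{lemma}

\begin{proof}
To obtain \eqref{eq:subgradient}, use $x^\pm$ as competitors in \eqref{eq:projection}. Next let $\chi$ be continuous, and suppose that $g:=\langle\cdot,y\rangle+u^+$ has the unique maximizing point $x^+$ in $D_\xi$. If $x_\tau$ maximizes $g+\tau\chi$, then
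$$
\tau\chi(x^+)\leq\max(g+\tau\chi)-\max g\leq\tau\chi(x_\tau).
$$
As $\tau\to0$ we have $g(x_\tau)\to\max g$. So $x_\tau\to x^+$, by upper semicontinuity and uniqueness. Hence $\max(g+\tau\chi)$ has derivative $\chi(x^+)$ at $\tau=0$. The minimum is treated in the same way. In particular, the integrands in \eqref{eq:deltaI} are measurable. All difference quotients are uniformly bounded, so we may differentiate under the integral in \eqref{eq:projection}, and then in the definition of $I$.
\end{proof}

Inequality \eqref{eq:subgradient} lets us pass from smooth shears to Steiner symmetrization with no regularity assumption on $K$:

\begin{corollary}\label{cor:flat}
If $\delta I(\chi)=0$ for all smooth $\chi$, then $I(K_t)\geq I(K)-O\big((1-t)^2\big)$ as $t\to1^-$.
\end{corollary}

\begin{proof}
By approximation, $\delta I(c)=0$. Since $f$ is increasing, \eqref{eq:subgradient} yields
$$
I(K_t)\geq\int_{\Gr(n,k)}f\big(|P_FK|+(t-1)b_F(c)\big)\,dF
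$$
for $t$ near $1$. By \eqref{eq:bounds} and Taylor's theorem, the right hand side equals $I(K)+(t-1)\delta I(c)+O((1-t)^2)$.
\end{proof}

\section{Proof of Theorem \ref{thm:rigidity}}\label{sec:rigidity}
For $Y\in\Gr(e^\perp,m)$ and $(y,t)\in Y\times[-1,1]$, put
$$
\varphi(y,t):=\omega(y)\,\big|P_{F(Y,y)}K_t\big|,\qquad
h_\xi(y,t):=\max_{D_\xi}\big(\langle\cdot,y\rangle+r+tc\big).
$$
We suppress the dependence on $Y$. Each $h_\xi$ is convex in $(y,t)$, and \eqref{eq:projection} reads
\begin{equation}\label{eq:phi}
\varphi(y,t)=\int_{P_ED}\big(h_\xi(y,t)+h_\xi(-y,-t)\big)\,d\xi.
\end{equation}
Thus $\varphi$ is continuous and convex, and $\varphi(-y,-t)=\varphi(y,t)$. Furthermore $\alpha\omega\leq\varphi\leq\beta\omega$, by \eqref{eq:bounds}. The argument now has three steps.

\subsection{Convexity of the rearrangements}
For $0<R\leq\infty$, let $B_R\subset Y$ be the closed ball of radius $R$ about the origin, with $B_\infty:=Y$. Consider the compact convex sets
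$$
S_R(\lambda,t):=\{y\in B_R\mid\varphi(y,t)\leq\lambda\}.
$$
The properties of $\varphi$ give $S_R(\lambda,-t)=-S_R(\lambda,t)$, and
\begin{equation}\label{eq:inclusion}
(1-\theta)S_R(\lambda_0,t_0)+\theta S_R(\lambda_1,t_1)\subset S_R(\lambda_\theta,t_\theta),
\end{equation}
where $(\lambda_\theta,t_\theta):=(1-\theta)(\lambda_0,t_0)+\theta(\lambda_1,t_1)$. The \emph{increasing rearrangement} of $\varphi(\cdot,t)$ on $B_R$ is
$$
\Lambda_R(v,t):=\min\big\{\lambda\;\big|\;|S_R(\lambda,t)|\geq v\big\},\qquad 0<v<|B_R|.
$$
It has the same distribution function, namely $\lambda\mapsto|S_R(\lambda,t)|$. By \eqref{eq:inclusion} and \eqref{eq:BM}, $\Lambda_R(v,t)$ is a convex function of $t$. It is also even in $t$, and therefore is nondecreasing on $[0,1]$.

\begin{lemma}\label{lem:equimeasurable}
$I(K_t)$ is nondecreasing on $[0,1]$. If \eqref{eq:flat} holds, then, for almost every $Y$, the volume $|S_\infty(\lambda,t)|$ is independent of $t\in[-1,1]$ for every $\lambda$. If moreover $p>-n$, then the same is true of $|S_R(\lambda,t)|$ for all $R$.
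\end{lemma}

\begin{proof}
Write
$$
\omega(y)^{-n-p}=\int\mathbf{1}_{B_R}(y)\,d\mu(R).
$$
Here $\mu$ is the unit mass at $R=\infty$ if $p=-n$. Otherwise $\mu$ has the positive density $-\frac{d}{dR}(1+R^2)^{-(n+p)/2}$ on $(0,\infty)$. By Lemma \ref{lem:chart},
\begin{align*}
I(K)-I(K_t)&=C_0\iint\Big(f\big(\varphi(y,1)\big)-f\big(\varphi(y,t)\big)\Big)\,\omega^{-n-p}\,dy\,dY\\
&=C_0\iiint\Big(f\big(\Lambda_R(v,1)\big)-f\big(\Lambda_R(v,t)\big)\Big)\,dv\,d\mu(R)\,dY.
\end{align*}
Fubini's theorem applies because the first integrand is $O(\omega^{-n})$, and $n>m$. Also, $f(\varphi(\cdot,t))$ is integrable on $B_R$ when $R<\infty$, and on $Y$ when $p=-n$. So each term could be replaced by its rearrangement. The last expression shows that $I(K_t)$ is nondecreasing on $[0,1]$.

Set $\Delta:=\Lambda_R(v,1)-\Lambda_R(v,0)\geq0$. By convexity, $\Lambda_R(v,t)\leq\Lambda_R(v,1)-(1-t)\Delta$ for $0\leq t\leq1$. So Fatou's lemma yields
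$$
\liminf_{t\to1^-}\frac{I(K)-I(K_t)}{1-t}\geq C_0\iiint\Lambda_R(v,1)^{p-1}\,\Delta\;dv\,d\mu(R)\,dY.
$$
If \eqref{eq:flat} holds, then $\Delta=0$ almost everywhere. Wherever $\Delta=0$, the even convex function $\Lambda_R(v,\cdot)$ is constant. Hence, for almost every $Y$ and $\mu$-almost every $R$, the distribution function $|S_R(\cdot,t)|$ does not depend on $t$. This is the assertion when $p=-n$. When $p>-n$, we reach all $R\in(0,\infty]$ by the continuity of $|S_R(\lambda,t)|$ in $R$.
\end{proof}

From now on we assume \eqref{eq:flat}, and call $Y$ \emph{good} if the conclusions of Lemma~\ref{lem:equimeasurable} hold for it.

\subsection{The sublevel sets move together}

\begin{lemma}\label{lem:translation}
For every good $Y$ there is a vector $a\in Y$ such that
\begin{equation}\label{eq:translation}
\varphi(y+ta,t)=\varphi(y,0)
\end{equation}
for all $y\in Y$ and $t\in[-1,1]$. If $p>-n$, then $a=0$.
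\end{lemma}

\begin{proof}
Write $S:=S_\infty$. Since $\varphi$ is convex and even, its minimum is $\lambda_*:=\varphi(0,0)$. Let $\lambda>\lambda_*$. Then $S(\lambda,0)$ has interior points, so the sets $S(\lambda,t)$ are convex bodies of the same volume. By \eqref{eq:inclusion},
$$
\tfrac12S(\lambda,1)+\tfrac12S(\lambda,-1)\subset S(\lambda,0).
$$
So equality holds in \eqref{eq:BM}, and in this inclusion. Hence $S(\lambda,\pm1)=S(\lambda,0)\pm a(\lambda)$ for some $a(\lambda)\in Y$. Applying \eqref{eq:inclusion} once more, and comparing volumes, we obtain
\begin{equation}\label{eq:cylinder}
S(\lambda,t)=S(\lambda,0)+t\,a(\lambda),\qquad -1\leq t\leq1.
\end{equation}

Fix $w\in Y$. By \eqref{eq:inclusion}, the function
$$
\max_{S(\lambda,t)}\langle\cdot,w\rangle=\max_{S(\lambda,0)}\langle\cdot,w\rangle+t\,\langle a(\lambda),w\rangle
$$
is concave on $(\lambda_*,\infty)\times[-1,1]$. Lemma \ref{lem:slope} shows that $\langle a(\lambda),w\rangle$ is constant. Since $w$ was arbitrary, $a(\lambda)$ is a constant vector $a$. As $\varphi\geq\lambda_*$, the sets $S(\lambda,t)$ with $\lambda>\lambda_*$ determine $\varphi$. So \eqref{eq:cylinder} gives \eqref{eq:translation}.

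Finally let $p>-n$, and put $A:=S(\lambda,0)$ for some $\lambda>\lambda_*$. Since $Y$ is good, $|(A+a)\cap B_R|=|A\cap B_R|$ for all $R$. Thus $\int_A|y+a|^2\,dy=\int_A|y|^2\,dy$. Since $A=-A$, it follows that $|a|^2|A|=0$.
\end{proof}

\subsection{The midpoints are coplanar}

\begin{lemma}\label{lem:midpoints}
Let $Y$ be good, and $a$ be as in Lemma \ref{lem:translation}. Then
$$
c(x')-c(x)=-\langle a,x'-x\rangle
$$
for all $x,x'\in\Omega$ with $x'-x\in Y$.
\end{lemma}

\begin{proof}
Put $\tilde c:=c+\langle a,\cdot\rangle$, and
$$
G_\xi(y,t):=h_\xi(y+ta,t)=\max_{D_\xi}\big(\langle\cdot,y\rangle+r+t\tilde c\big).
$$
This function is convex in $(y,t)$. So
$$
d_\xi(y):=G_\xi(y,1)+G_\xi(y,-1)-2G_\xi(y,0)\geq0.
$$
By \eqref{eq:phi} and \eqref{eq:translation}, $\int\big(d_\xi(y)+d_\xi(-y)\big)\,d\xi=0$ for every $y$. Let $y$ range over a countable dense subset of $Y$, and use the continuity of $d_\xi$. We find that $d_\xi\equiv0$ for almost every $\xi$.

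For such $\xi$, the function $G_\xi(y,\cdot)$ is affine for every $y$. By Lemma \ref{lem:slope}, its slope is a number $\sigma_\xi$ which does not depend on $y$. Thus $G_\xi(\cdot,1)=G_\xi(\cdot,-1)+2\sigma_\xi$. The functions $r\pm\tilde c$ are concave and upper semicontinuous on $D_\xi$. So Legendre duality gives
$$
r(x)\pm\tilde c(x)=\inf_{y\in Y}\big(G_\xi(y,\pm1)-\langle x,y\rangle\big),\qquad x\in D_\xi.
$$
Subtracting these two identities yields $\tilde c=\sigma_\xi$ on $D_\xi$. This proves the assertion for almost every value of $P_Ex=P_Ex'$. The remaining values follow by the continuity of $c$ on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
The monotonicity was shown in Lemma \ref{lem:equimeasurable}. Assume \eqref{eq:flat}. The good subspaces have full measure and positive dimension, so they span $e^\perp$. By Lemma \ref{lem:midpoints}, the partial derivatives of $c$ with respect to some basis of $e^\perp$ are constant on $\Omega$. By Lemma \ref{lem:translation}, they vanish if $p>-n$. Hence $c$ agrees on $\Omega$ with an affine function $\ell$, which is constant if $p>-n$. The affine reflection
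$$
x+ze\longmapsto x+\big(2\ell(x)-z\big)e
$$
then preserves $\inte K$, and therefore $K$. It is orthogonal when $\ell$ is constant.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:direction}}\label{sec:proofs}
When $\partial K$ is $\C^2$, let $H^\pm(x):=H_{k,p}\big(x+u^\pm(x)e\big)$ for $x\in\Omega$. These functions are bounded and continuous. The following formula is proved in Appendix \ref{app:curvature}.

\begin{proposition}\label{prop:curvature}
If $\partial K$ is $\C^2$, then, for all continuous functions $\chi$ on $D$,
$$
\delta I(\chi)=C_0\int_\Omega\chi\,\big(H^+-H^-\big)\,dx.
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:direction}]
In case (a), Lemma \ref{lem:variation} gives $\delta I(\chi)=0$ for all smooth $\chi$. In case (b), note that $\delta I(1)=0$ by \eqref{eq:deltaI}, which expresses the invariance of $I$ under translations. By Proposition \ref{prop:curvature}, the nonpositive function $H^+-H^-$ then has integral zero. So it vanishes, and again $\delta I(\chi)=0$ for all smooth $\chi$.

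In either case, Corollary \ref{cor:flat} and Lemma \ref{lem:equimeasurable} yield
$$
0\leq I(K)-I(K_t)\leq O\big((1-t)^2\big).
$$
Hence \eqref{eq:flat} holds, and Theorem \ref{thm:rigidity} provides the reflection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $p=-n$. The vector field $\chi(\pi q)e$ which generates a shear is divergence free, and may be cut off away from $K$. So a critical point of $\Phi_k$ satisfies condition (a) of Theorem \ref{thm:direction} for every $e$. A $\C^2$ body with constant $H_k$ satisfies condition (b) for every $e$. In both cases $K$ admits an affine reflection in every direction.

It is classical that $K$ must then be an ellipsoid, and we recall the argument. The property is affinely invariant, so we may assume that the ellipsoid of least volume containing $K$ is the unit ball. Since that ellipsoid is unique, every affine symmetry of $K$ is orthogonal. Thus $K$ is invariant under the reflection in $e^\perp$ for every $e$, and hence is a ball.

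Conversely, let $K$ be an ellipsoid, and $\Psi_\tau$ be a flow as in the definition of a critical point. For small $\tau$, $\Psi_\tau K$ is a smooth convex body of positive curvature and volume $|K|$, whose support function depends smoothly on $\tau$. So $\Phi_k(\Psi_\tau K)$ is differentiable. It has a minimum at $\tau=0$, since ellipsoids minimize $\Phi_k$ among convex bodies of a given volume \cite[Thm.~1.3]{milman-yehudayoff2023}. Thus $K$ is critical. Lemma \ref{lem:variation} and Proposition \ref{prop:curvature} now give $H^+=H^-$ for every $e$. Any two points of $\partial K$ bound a chord which meets $\inte K$, so $H_k$ is constant.
\end{proof}

If $p>-n$ and (a) or (b) holds for every $e$, then the reflections are orthogonal from the start. They all fix the centroid of $K$, so $K$ is a ball, as was claimed in the introduction.

\appendix

\section{The Density of the First Variation}\label{app:curvature}
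We need the Jacobian of the action of a linear map on a Grassmannian, cf.~\cite{furstenberg-tzkoni1971}. Let $A\colon V\to V'$ be a linear isomorphism between Euclidean spaces of dimension $n-1$. For $Y\in\Gr(V,m)$, let $J(Y)$ be the factor by which $A$ multiplies volume in $Y$. Then the substitution $L=AY$ gives
\begin{equation}\label{eq:jacobian}
dL=|\det A|^m\,J(Y)^{-(n-1)}\,dY.
\end{equation}
Indeed, the tangent space of $\Gr(V,m)$ at $Y$ is $\operatorname{Hom}(Y,V/Y)$, and $A$ multiplies volume in $V/Y$ by $|\det A|/J$. So the Jacobian is $(|\det A|/J)^mJ^{-(n-1-m)}$.

\begin{proof}[Proof of Proposition \ref{prop:curvature}]
Put $w(F):=|P_FK|^{p-1}$. By \eqref{eq:deltaI} and Lemma \ref{lem:chart}, $\delta I(\chi)=C_0(T^+-T^-)$, where
$$
T^\pm:=\iiint\chi\big(x^\pm(\xi,y)\big)\,w\big(F(Y,y)\big)\,\omega(y)^{-n-1}\,d\xi\,dy\,dY.
$$
We show that $T^+=\int_\Omega\chi H^+\,dx$. The computation for $T^-$ is the same, with $u^-$ in place of $u:=u^+$, and $\nabla^2u^-$ in place of $-\nabla^2u$.

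Fix $Y$, $y\in Y$, and $\xi\in P_E\Omega$, and let $F:=F(Y,y)$. Let $x$ maximize $\langle\cdot,y\rangle+u$ on $D_\xi$, and set $q:=x+u(x)e$. We claim that $x\in\Omega$. The point $P_Fq$ is the top of the fiber of $P_FK$ over $\xi$, and $\xi$ is an interior point of $P_ED$. So an outward normal $\nu\in F$ of $P_FK$ at $P_Fq$ satisfies $\langle\nu,e+y\rangle>0$. Hence $\langle\nu,e\rangle=\langle\nu,P_Fe\rangle>0$. But $\nu$ is also normal to $K$ at $q$. Since $\partial K$ is $\C^1$, its normals over $\partial\Omega$ are orthogonal to $e$. This proves the claim.

By concavity of $u$, the maximizing points are therefore exactly the preimages of $(\xi,y)$ under the $\C^1$ map
$$
\Omega\ni x\longmapsto\big(P_Ex,\,-P_Y\nabla u(x)\big)\in P_E\Omega\times Y.
$$
Almost every point of the target has exactly one preimage, and the Jacobian of the map is $\det(-\nabla^2u|_Y)\geq0$. So the area formula and Fubini's theorem give
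\begin{equation}\label{eq:T}
T^+=\int_\Omega\chi(x)\int_{\Gr(e^\perp,m)}w\big(F(Y,y)\big)\,\omega(y)^{-n-1}\det\big(-\nabla^2u|_Y\big)\,dY\,dx,
\end{equation}
where now $y=-P_Y\nabla u(x)$.

Fix $x\in\Omega$, and define $A\colon e^\perp\to T_qM$ by $Av:=v+\langle\nabla u,v\rangle e$. Then
$$
|\det A|=W:=\sqrt{1+|\nabla u|^2},\qquad J(Y)=\omega(y).
$$
The subspace $L:=AY$ is orthogonal to $E$ and to $e+y$, so $L^\perp=F(Y,y)$. Since $\II_q(Av,Av)=-\nabla^2u(v,v)/W$, we have
$$
\det\big(\II_q|_L\big)=W^{-m}\,\omega^{-2}\det\big(-\nabla^2u|_Y\big).
$$
Together with \eqref{eq:jacobian}, this yields
$$
\det\big(\II_q|_L\big)\,dL=\omega^{-n-1}\det\big(-\nabla^2u|_Y\big)\,dY.
$$
So the inner integral in \eqref{eq:T} equals $H^+(x)$.
\end{proof}

\section{Variations by Minkowski Addition}\label{app:minkowski}
The flows used above need not preserve convexity. Zou--Xiong \cite{zou-xiong2019} studied the first variation of $\Phi_k$ under Minkowski addition, which does preserve it. For strictly convex bodies, these variations already suffice.

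\begin{corollary}
Let $K\subset\R^n$ be a strictly convex body, and $1\leq k\leq n-1$. Suppose that
$$
\frac{d}{d\tau}\Big|_{\tau=0^+}\frac{\Phi_k(K+\tau A)}{|K+\tau A|^{k/n}}=0
$$
for every convex body $A$. Then $K$ is an ellipsoid.
\end{corollary}

\begin{proof}
Let $g$ be the support function of $A$, and let $\nu$ denote outward unit normals. The derivative of $|K+\tau A|$ at $0^+$ is $\int_{\partial K}g(\nu)$, and similarly for each projection \cite[Sec.~5.1]{schneider2014}. These volumes are polynomials in $\tau$ with uniformly bounded coefficients. So the hypothesis says that
\begin{equation}\label{eq:minkowski}
\int_{\Gr(n,k)}|P_FK|^{-n-1}\int_{\partial P_FK}g(\nu)\;dF=\gamma\int_{\partial K}g(\nu),
\end{equation}
where $\gamma$ does not depend on $A$. Differences of support functions are dense among continuous functions on $\Sph^{n-1}$. Hence \eqref{eq:minkowski} holds for every continuous $g$.

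By strict convexity, each $\nu$ is normal to $K$ at a unique point $q(\nu)$, which depends continuously on $\nu$. Given $e$ and a smooth function $\chi$ on $e^\perp$, take
$$
g(\nu):=\chi\big(\pi q(\nu)\big)\langle e,\nu\rangle.
$$
The upper and lower parts of $\partial K$ contribute $\pm\int_\Omega\chi\,dx$ to $\int_{\partial K}g(\nu)$, so the right hand side of \eqref{eq:minkowski} vanishes. On the upper and lower parts of $\partial P_FK$, for $F=F(Y,y)$, the area element multiplied by $\langle e,\nu\rangle=\langle e+y,\nu\rangle/\omega^2$ equals $\pm d\xi/\omega$. On the rest of $\partial P_FK$ we have $\langle e,\nu\rangle=0$. So the left hand side of \eqref{eq:minkowski} is $\delta I(\chi)$, with $p=-n$. Thus condition (a) of Theorem \ref{thm:direction} holds for every $e$, and we conclude as in the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{alexandrov1962}
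A.~D. Alexandrov, \emph{A characteristic property of spheres}, Ann. Mat. Pura Appl. (4) \textbf{58} (1962), 303--315.

\bibitem{dai-wang2026a}
J.~Dai and T.~Wang, \emph{A positive solution to the $L^p$ projection centroid conjecture}, arXiv:2605.20840 (2026).

\bibitem{dai-wang2026b}
J.~Dai and T.~Wang, \emph{Overdetermined affine elliptic problems and characterizations of ellipsoids}, arXiv:2611.40385 (2026).

\bibitem{furstenberg-tzkoni1971}
H.~Furstenberg and I.~Tzkoni, \emph{Spherical functions and integral geometry}, Israel J. Math. \textbf{10} (1971), 327--338.

\bibitem{ghomi2026}
M.~Ghomi, \emph{Mean curvatures and symmetry of convex hypersurfaces}, arXiv preprint (2026).

\bibitem{grinberg1991}
E.~L. Grinberg, \emph{Isoperimetric inequalities and identities for $k$-dimensional cross-sections of convex bodies}, Math. Ann. \textbf{291} (1991), 75--86.

\bibitem{hadwiger1957}
H.~Hadwiger, \emph{Vorlesungen \"uber Inhalt, Oberfl\"ache und Isoperimetrie}, Springer, Berlin, 1957.

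\bibitem{li-nirenberg2006}
Y.~Y. Li and L.~Nirenberg, \emph{A geometric problem and the Hopf lemma. II}, Chinese Ann. Math. Ser. B \textbf{27} (2006), 193--218.

\bibitem{li-yan-yao2021}
Y.~Y. Li, X.~Yan, and Y.~Yao, \emph{Symmetry of hypersurfaces with ordered mean curvature in one direction}, Calc. Var. Partial Differential Equations \textbf{60} (2021), Paper No.~173.

\bibitem{lin-xing2026}
Y.~Lin and S.~Xing, \emph{Fixed point rigidity of the operator $\Gamma_p\Pi_p^\ast$ and the LYZ conjecture}, arXiv:2605.25666 (2026).

\bibitem{lutwak1984}
E.~Lutwak, \emph{A general isepiphanic inequality}, Proc. Amer. Math. Soc. \textbf{90} (1984), 415--421.

\bibitem{lutwak1988}
E.~Lutwak, \emph{Inequalities for Hadwiger's harmonic quermassintegrals}, Math. Ann. \textbf{280} (1988), 165--175.

\bibitem{msy2025}
E.~Milman, S.~Shabelman, and A.~Yehudayoff, \emph{Fixed and periodic points of the intersection body operator}, Invent. Math. \textbf{241} (2025), 509--558.

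\bibitem{milman-yehudayoff2023}
E.~Milman and A.~Yehudayoff, \emph{Sharp isoperimetric inequalities for affine quermassintegrals}, J. Amer. Math. Soc. \textbf{36} (2023), 1061--1101.

\bibitem{schneider2014}
R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd expanded ed., Cambridge University Press, Cambridge, 2014.

\bibitem{shephard1964}
G.~C. Shephard, \emph{Shadow systems of convex sets}, Israel J. Math. \textbf{2} (1964), 229--236.

\bibitem{zhang-qiu2026}
X.~Zhang and D.~Qiu, \emph{Stationarity equations for fractional affine area measures: ellipsoid rigidity and polytopal solutions}, arXiv:2610.21024 (2026).

\bibitem{zou-xiong2019}
D.~Zou and G.~Xiong, \emph{New affine inequalities and projection mean ellipsoids}, Calc. Var. Partial Differential Equations \textbf{58} (2019), Paper No.~44.

\end{thebibliography}

\end{document}
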